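\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathcal X}
\newcommand{\V}{\mathcal V}
\newcommand{\dd}{\mathsf d}
\newcommand{\B}{\mathsf B}
\newcommand{\eps}{\varepsilon}
\newcommand{\GK}{\operatorname{GK}}
\newcommand{\ADO}{\operatorname{ADO}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\tet}{\operatorname{tet}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\begin{document}
\title[Volume conjecture for generalized Kashaev invariants]{The volume conjecture for generalized Kashaev invariants of highly twisted knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
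\begin{abstract}
J.~Murakami conjectured that his generalized Kashaev invariant of a hyperbolic knot in a closed three manifold $M$ grows according to the complex volume. In every $M$ we construct hyperbolic knots of arbitrarily large volume for which the conjecture is true if all cubes vanish on $H^1(M;\Z/2)$, and false otherwise. We also prove Kashaev's original conjecture for two-bridge knots with sufficiently many crossings in each twist region.
\end{abstract}
\maketitle

\section*{Introduction}
Kashaev's invariant $\langle K\rangle_N$ of a link in $S^3$ is a value of the $N$-th colored Jones polynomial \cite{MM}. Its growth is the subject of the following conjecture of \cite{Ka}, in the complexified form of \cite{MMOTY}.

\begin{conjecture}
For a hyperbolic knot $K$ in $S^3$,
$$\langle K\rangle_N\sim\exp\frac N{2\pi}\big(\Vol(K)+i\CS(K)\big)\qquad(N\to\infty).$$
\end{conjecture}

It is proved for knots with at most seven crossings \cite{O1,OY,O2}, for all but finitely many twist knots \cite{CZ}, and, in the preprint \cite{M2}, for double twist knots. The volumes of these knots are bounded. Examples of large volume are known among links with many components \cite{V}.

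J.~Murakami \cite{M1} used the Hennings invariant to extend $\langle K\rangle_N$ to links in a closed oriented three manifold $M$. We write $\GK_N(K)$ for the $SO(3)$ version of his invariant, which is defined for odd $N$.

\begin{conjecture}[{\cite[Conjectures 3 and 4]{M1}}]
For a hyperbolic knot $K$ in $M$,
$$\GK_N(K)\sim\exp\frac N{2\pi}\big(\Vol(K)+i\CS(K)\big).$$
More precisely, $\pi\log(\GK_N/\GK_{N-2})$ tends to $\Vol(K)+i\CS(K)$ modulo $\pi^2i/2$.
\end{conjecture}

The evidence in \cite{M1} is numerical. It concerns certain knots in the lens spaces $L(f,1)$, and it supports the conjecture except when $f\equiv2\pmod4$. For related invariants, the growth rate is known for fundamental shadow links in connected sums of copies of $S^2\times S^1$ \cite{C,CGP}.

In this paper we decide Conjecture 2 for a family of knots in every three manifold. Call $M$ \emph{even} if $x^3=0$ for all $x\in H^1(M;\Z/2)$, and \emph{odd} otherwise. Homology spheres are even, and $L(f,1)$ is odd exactly when $f\equiv2\pmod4$.

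\begin{theorem}\label{t1}
Every closed connected oriented three manifold $M$ contains hyperbolic knots $K$ of arbitrarily large volume with the following property.
\begin{enumerate}
\item[(i)] If $M$ is even, there are a constant $C_K\ne0$ and fourth roots of unity $\omega_N$ such that
\begin{equation}\label{main}
\GK_N(K)=C_K\,\omega_N\,N^{3/2}\,e^{\frac N{2\pi}(\Vol(K)+i\CS(K))}\big(1+O(1/N)\big).
\end{equation}
\item[(ii)] If $M$ is odd, then $\limsup_N\frac{2\pi}N\log|\GK_N(K)|<\Vol(K)$.
\end{enumerate}
\end{theorem}

So both forms of Conjecture 2 hold for infinitely many knots in every even manifold. Both fail in every odd manifold, for example in $\mathbb RP^3$. In $S^3$ we obtain the following explicit family, for $N$ of both parities.

\begin{theorem}\label{t2}
For each $k\ge2$ there is $n_0$ with the following property. If $K$ is the two-bridge knot or link with Conway notation $(n_1,\dots,n_k)$ and all $|n_j|\ge n_0$, then $\langle K\rangle_N$ is given by the right side of \eqref{main} with $\omega_N^8=1$. In particular, Conjecture 1 holds for $K$, with $\CS$ taken modulo $\pi^2/2$.
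\end{theorem}

Both results come from theorems on long Dehn fillings of fundamental shadow link complements. The Chen--Yang conjecture, which concerns semisimple invariants at another root of unity, was recently proved for closed manifolds of this kind by Shen \cite{S} and by Meng, Wu, Yang and Yang \cite{MWYY}, following work of Wong and Yang \cite{WY}. We use their scheme: localize near the complete structure, cancel the largest terms by a reflection symmetry suggested in \cite{ChM}, and identify a critical value with the complex volume. Here the scheme is applied to the non-semisimple $6j$-symbols of Costantino and Murakami \cite{CM}, which are also used in \cite{M2}. These symbols need a different upper bound from that of \cite{BDKY}, and we prove their reflection symmetry by interpolation.

\begin{remark}
Theorem \ref{t1} suggests that Conjecture 2 should be restricted to even manifolds. We do not prove this corrected conjecture for all knots; it contains Conjecture 1 for odd $N$. Our thresholds are not explicit, Theorem \ref{t3} below has a homological hypothesis which we could not remove, and the examples tabulated in \cite{M1} are not covered.
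\end{remark}

In Section 1, we write $\GK_N$ as a limit of sums of colored Alexander invariants. In Section 2, we estimate the $6j$-symbols. In Section 3, we study surgeries on fundamental shadow links. In Section 4, we prove the theorems.

\section{The generalized Kashaev invariant as a limit}
\subsection{Notations}
Let $N\ge2$, $h=(N-1)/2$, $q^x=e^{\pi ix/N}$, $\{x\}=q^x-q^{-x}$, $\{k\}!=\{1\}\cdots\{k\}$ and $H_N=\{-2h,-2h+2,\dots,2h\}$. Put
$$\dd(\alpha)=(-1)^{N-1}N\frac{\sin(\pi\alpha/N)}{\sin\pi\alpha},\quad
\vartheta(\alpha)^g=q^{g(\alpha^2-4h^2)/2},\quad
\qb{y+k}{y}=\prod_{j=1}^k\frac{\{y+j\}}{\{j\}}.$$
The Lobachevsky function is $\Lambda$, and $v_8=8\Lambda(\pi/4)$. Vectors have the maximum norm, and $C$ denotes constants independent of $N$. The sign convention for $\CS$ is that of \cite{WY}.

\subsection{Colored Alexander invariants of graphs}
Let $\mathcal U$ be quantum $sl_2$ with generators $\mathsf E$, $\mathsf F$, $\mathsf K=q^{\mathsf H}$ and with $\mathsf E^N=\mathsf F^N=0$. Let $\X_\alpha$ be its $N$-dimensional module with weights $\alpha+H_N$. We write $\ADO$ for the invariant of framed colored trivalent graphs of \cite{CM}, in the notation of \cite[\S2.2]{CGP}. It is $\dd(\alpha)$ times the scalar obtained by cutting an edge colored $\alpha$. For a link with all colors $0$ it is Kashaev's invariant, up to sign and a fixed power of $\vartheta(0)$. We use the following rules.
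\begin{enumerate}
\item[(G1)] Reversing an edge replaces $\alpha$ by $-\alpha$. A vertex is \emph{admissible} if its incoming colors have sum in $H_N$. The theta graph has value $1$, and $\ADO$ is multiplicative under connected sum at a vertex.
\item[(G2)] A positive twist on an edge gives the factor $\vartheta(\alpha)$. A positive half twist of the edges $\alpha,\beta$ at a vertex with third edge $\gamma$ gives $\vartheta(\gamma)^{1/2}\vartheta(\alpha)^{-1/2}\vartheta(\beta)^{-1/2}$.
\item[(G3)] If $\alpha+\beta\notin\Z$, two parallel strands colored $\alpha,\beta$ equal the sum, over $\gamma\in\alpha+\beta+H_N$, of $\dd(\gamma)$ times their fusion into an edge $\gamma$.
\item[(G4)] Let $N$ be odd and $\eps\notin\Z$. Suppose three parallel strands, whose colors have sum in $H_N$, pass through a $0$-framed unknot colored by $\sum_{\beta\in\eps+H_N}\dd(\beta)\X_\beta$. Then the unknot can be removed and the strands cut and capped by two vertices, at the cost of a factor $N^3$.
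\end{enumerate}
Rule (G4) follows from (G3) and the two-strand encircling identity of \cite[Appendix A]{BCGP}, first for generic colors and then by continuity.

\subsection{The right integral}
Let $N$ be odd. Present a link $K\subset M$ by $K\cup L\subset S^3$, where $L$ is a surgery link, and let $\B$ be the linking matrix of $K\cup L$. To define $\GK_N(K)$, one cuts a component of $K$, colors $K$ by $\X_0$, and applies a functional $\phi^{SO(3)}$ to the universal invariant along each component of $L$. The result is divided by $\psi_+^{\sigma_+}\psi_-^{\sigma_-}$, where $\sigma_\pm$ count the positive and negative eigenvalues of the linking matrix of $L$. Each $\psi_\pm$ is a fourth root of unity times $1+O(1/N)$; see \cite[\S4.5]{M1}.

The next lemma is a version of the comparison theorem of \cite{DGP}. We include a proof because our root of unity is different.

\begin{lemma}\label{limit}
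Assign to each component of $K\cup L$ a real number $\eps_j$ with $|\eps_j|\le1/10$, so that $\eps_j\neq0$ and $(\B\eps)_j=0$ for all $j$ in $L$. For $0<|s|\le1$ put
$$Z(s)=\sum_{\alpha_j\in s\eps_j+H_N\ (j\in L)}\ \prod_{j\in L}\dd(\alpha_j)\ \ADO(K\cup L),$$
where $K$ is colored by $s\eps$. Then $Z$ is holomorphic for $|s|\le1$, and
$$\GK_N(K)=\psi_+^{-\sigma_+}\psi_-^{-\sigma_-}(-N^{-3/2})^{|L|}Z(0).$$
\end{lemma}
\begin{proof}
For a number $\eps\notin\Z$ let $\phi_\eps=\sum_{\alpha\in\eps+H_N}\dd(\alpha)\operatorname{tr}_{\X_\alpha}$, and put $X_\alpha=q^\alpha+q^{-\alpha}$. The element $\mathsf E^a\mathsf F^a$ acts on the weight $\lambda$ of $\X_\alpha$ by $\{1\}^{-2a}\prod_{j=0}^{a-1}(-X_\alpha-X_{\lambda-1-2j})$. The $X_\alpha$ are the roots of the monic polynomial $P$ with $P(w+w^{-1})=w^N+w^{-N}-2\cos\pi\eps$, and $P'(X_\alpha)=N^2/\dd(\alpha)$. Hence $\sum\dd(\alpha)X_\alpha^k=N^2\delta_{k,N-1}$ for $k<N$. Summing over $\lambda\in\eps+2\Z$ modulo $2N$, we get
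$$\phi_\eps(\mathsf E^a\mathsf F^b\mathsf K^n)=N^3\{1\}^{2-2N}q^{n\eps}\quad\text{if $a=b=N-1$ and $N\mid n$,}$$
and $0$ otherwise. So $\phi_\eps$ is entire in $\eps$. Comparison with the right integral in \cite[\S1.2 and \S4.5]{M1} gives $\phi^{SO(3)}=-N^{-3/2}\phi_0$.

The $R$-matrix is $q^{\mathsf H\otimes\mathsf H/2}$ times an element of $\mathcal U\otimes\mathcal U$. On the component $j$ write $\mathsf H=s\eps_j+\mathsf H^\circ$, so that $\mathsf H^\circ$ has even eigenvalues. At a crossing of $j$ with $k$, the Gaussian factor is the product of a scalar, of $q^{\pm\mathsf H^\circ\otimes\mathsf H^\circ/2}$, and of $q^{\pm s\eps_k\mathsf H^\circ/2}\otimes q^{\pm s\eps_j\mathsf H^\circ/2}$. The second factor is a fixed polynomial in the elements $q^{\mathsf H^\circ}$, which are scalar multiples of $\mathsf K$. The factors of the third kind commute with $\mathsf E,\mathsf F$ up to scalars. On the component $j$ they collect to $q^{s(\B\eps)_j\mathsf H^\circ}$, which is $1$ for $j\in L$.

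Thus $Z(s)$ is obtained by applying the $\phi_{s\eps_j}$ to an element of $\mathcal U^{\otimes L}$ depending holomorphically on $s$. At $s=0$ this element is the one used in \cite{M1}, modulo $\mathsf K^N=1$, by \cite[Lemma 2]{M1}.
\end{proof}

\section{Quantum $6j$-symbols}
\subsection{A symmetric expression}
Color a planar tetrahedral graph by $\alpha=(2a,2b,2c,2d,2e,2f)$. Admissibility means that
$$k_1=h+a+f-c,\quad k_2=h+d+e-c,\quad k_3=h+a+b-e,\quad k_4=h+b+d-f$$
lie in $\{0,\dots,N-1\}$. By \cite[\S\S1.4--1.5]{CM}, its invariant is
\begin{equation}\label{cm}
\tet(\alpha)=(-1)^{N-1}\frac{\{k_2\}!\{k_3\}!}{\{k_1\}!\{k_4\}!}
\qb{2h+2e}{h+a+b+e}\qb{2h+2e}{h+e+c-d}^{-1}\sum_zR_\alpha(z),
\end{equation}
where $\max(0,k_2-k_4)\le z\le\min(k_1,k_2)$ and
\begin{multline*}
R_\alpha(z)=\qb{h+a+f+c}{z+2c}\qb{h+a+c-f+z}{h+a+c-f}\\
\times\qb{2h+b+f+e-c-z}{h+b+f-d}\qb{h+d+c-e+z}{h+d+f-b}.
\end{multline*}
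For fixed $k_1,\dots,k_4$ it is holomorphic in the colors.

We rewrite \eqref{cm} with the double sine function
$$\log\sigma(y)=\int_0^\infty\Big(\frac y{Nt}-\frac{\sinh2yt}{2\sinh t\,\sinh Nt}\Big)\frac{dt}t\qquad\Big(|\re y|<\frac{N+1}2\Big).$$
Put $S(x)=\sigma(x-h)$. These functions are meromorphic on $\C$, with $\sigma(y)\sigma(-y)=1$, $S(x)=2\sin(\pi x/N)S(x-1)$ and $S(0)=N^{-1/2}$. Hence $\qb{y+k}y=N^{-1/2}S(y+k)/(S(y)S(k))$. The integral gives
\begin{equation}\label{sig}
\log\sigma(y)=-\frac N\pi\Lambda\Big(\frac\pi2+\frac{\pi y}N\Big)+O(1/N)
\end{equation}
when $y/N$ stays in a compact subset of the strip $|\re|<1/2$. It also gives $(\log\sigma)'=O(\log N)$ for $|\re y|\le N/2$, $|\im y|\le1$.

Put $T=(c,-c,e+f-b,e+f+b)$ and $Q=(f+a,e+d,f-a,e-d)$. The sixteen differences $Q_l-T_j$ are
\begin{equation}\label{16}
f\pm a\pm c,\quad e\pm d\pm c,\quad-e\pm a\pm b,\quad-f\pm b\pm d.
\end{equation}
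With $\zeta=z+c$, $x_j=\zeta-T_j$ and $y_l=h+Q_l-\zeta$, define
\begin{align*}
W(\alpha)&=\prod_{j,l}\sigma(Q_l-T_j)^{1/2}\sum_\zeta\prod_{j=1}^4\frac1{S(x_j)S(y_j)},\\
G(u,v,w)&=\sigma(u+v+w)^{-3/2}\big(\sigma(u+v-w)\sigma(u-v+w)\sigma(v+w-u)\big)^{1/2}.
\end{align*}
Square roots are defined by $\log\sigma$ in its strip. Outside the strip we only use the squares of our formulas.

\begin{lemma}\label{gauge}
We have
$$\tet(\alpha)=(-1)^{N-1}N^{-2}W(\alpha)\,G(a,f,-c)G(b,d,-f)G(-a,-b,e)G(-d,-e,c).$$
The function $W$ is invariant under rotations of the tetrahedron, and
$$N^{-4}W(\alpha)^2=\tet(\alpha)\tet(-\alpha)=\sum_zR_\alpha(z)\sum_zR_{-\alpha}(z).$$
\end{lemma}
\begin{proof}
Express \eqref{cm} by $S$ and use $S(x)S(2h-x)=1$. The result is $(-1)^{N-1}N^{-2}$ times the sum in $W$, multiplied by
\begin{multline*}
\sigma(a+f+c)\sigma(c-a-f)\sigma(f-a-c)\cdot\sigma(f-b-d)\sigma(d-b-f)\sigma(b-d-f)\\
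\cdot\sigma(a+b-e)^2\sigma(-a-b-e)\cdot\sigma(d+e-c)^2\sigma(e+c-d).
\end{multline*}
Dividing each of these four groups by the square roots from the matching group in \eqref{16} gives the four factors $G$.

Both $\tet$ and the product of the $G$ are invariant under rotations, so $W$ is too. One rotation sends $(a,b,c,d,e,f)$ to $(-d,-b,-c,-a,-f,-e)$, and the formula for $W$ is symmetric under $(a,f)\leftrightarrow(d,e)$. So $W(-\alpha)=W(\alpha)$. Finally, each $G$, and the factor in front of the sum in \eqref{cm}, is inverted by $\alpha\mapsto-\alpha$.
\end{proof}

\subsection{An upper bound}
\begin{lemma}\label{bound}
For admissible $\alpha$ with $|\im\alpha|\le1$,
$$|\tet(\alpha)\tet(-\alpha)|\le N^Ce^{2Nv_8/\pi}.$$
For each $\delta>0$ there is $\eta>0$ such that $v_8$ can be replaced by $v_8-\eta$, unless $|\alpha-Nx|<\delta N$ for some $x\in\Z^6$ whose sum at every vertex is even.
\end{lemma}
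\begin{proof}
Write $\ell(y)=\Lambda(\pi\re y/N)$. Comparing sums of $\log|2\sin|$ with integrals gives
$$\Big|\qb{y+k}y\Big|\le N^Ce^{\frac N\pi(\ell(y)+\ell(k)-\ell(y+k))}$$
for $0\le k<N$ and bounded $\im y$. Therefore
\begin{equation}\label{term}
|R_\alpha(z)|\le N^C\exp\frac N\pi\Big(\sum_j\ell(x_j)+\sum_l\ell(y_l)+\rho(\alpha)\Big),
\end{equation}
where $\rho$ is a signed sum of four terms $\ell(N/2+\text{a linear form in }\alpha)$. So $\rho$ is odd in $\alpha$, and it cancels in the last product of Lemma \ref{gauge}.

If $u+v\equiv p\pmod\pi$ with $0\le p\le\pi$, then $\Lambda(u)+\Lambda(v)\le2\Lambda(p/2)$, as one sees by differentiating in $u$. Let $p_{jl}\in[-\pi/2,\pi/2]$ be congruent to $\pi\re(Q_l-T_j)/N$ modulo $\pi$. Averaging over the sixteen pairs $(x_j,y_l)$, we get
$$\sum_j\ell(x_j)+\sum_l\ell(y_l)\le\frac12\sum_{j,l}\Lambda\Big(\frac\pi4+\frac{p_{jl}}2\Big)+O\Big(\frac{\log N}N\Big).$$
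For $-\alpha$ the $p_{jl}$ change sign. Since $\Lambda$ is strictly concave on $[0,\pi/2]$, the two main terms add up to at most $16\Lambda(\pi/4)=2v_8$, with equality only if all $p_{jl}=0$. By \eqref{16}, this means $\re\alpha=Nx$ with $x$ as stated. Compactness gives $\eta$.
\end{proof}

\subsection{Reflection symmetry}
From now on $\theta=\pi\alpha/N$.

\begin{lemma}\label{local}
There are $\delta_0,\eta>0$ and holomorphic functions $W^\circ(\alpha)$ on $|\alpha|<\delta_0N$, even in each of the six variables, with the following properties.
\begin{enumerate}
\item[(a)] $|W-W^\circ|\le Ce^{N(v_8-\eta)/\pi}$ at admissible points with $|\im\alpha|\le1$.
\item[(b)] Uniformly, $W^\circ=\sqrt N\,(A(\theta)+O(1/N))\,e^{NV(\theta)/\pi}$. Here $A$ and $V$ are holomorphic and even in each variable, $A$ has no zero, and
$V=v_8-\frac14\sum\theta_j^2+O(|\theta|^4)$.
\item[(c)] For small positive $\theta$, $V(\theta)$ is the volume of the truncated hyperbolic tetrahedron with dihedral angles $\theta$.
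\end{enumerate}
\end{lemma}
\begin{proof}
Let $W_1$ be defined as $W$, with the sum replaced by the integral over $N/8\le\zeta\le3N/8$. It is holomorphic for $|\alpha|<\delta N$ with $\delta$ small. Put $\tau=\pi\zeta/N$. By \eqref{sig}, the integrand together with its prefactor is $(A_1(\theta,\tau)+O(1/N))e^{NU(\theta,\tau)/\pi}$, where $A_1\ne0$ and
$$U(0,\tau)=4\Lambda(\tau)+4\Lambda(\pi/2-\tau).$$
This function has a unique and nondegenerate maximum $v_8$ on $[0,\pi/2]$, at $\tau=\pi/4$. The saddle point method gives the expansion in (b) for $W_1$. Using $\sum Q_l=\sum T_j$, $\Lambda''(\pi/4)=-1$ and $\Lambda''(\pi/2)=0$, one finds $V=v_8-\frac14\sum\theta_j^2+O(|\theta|^3)$.

Next we prove (a) for $W_1$. By \eqref{term}, the terms outside the interval, and those near its ends, satisfy the required bound when $\delta$ is small. By the residue theorem, the remaining sum differs from the integral by integrals over the sides of a rectangle $|\im\zeta|\le\kappa N$. The kernel is $O(e^{-2\pi\kappa N})$ on the horizontal sides, and it is bounded on vertical sides placed midway between summation points. Since $U(0,\tau)$ is real for real $\tau$,
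$$\re U(\theta,\tau)\le U(0,\re\tau)+O(\kappa^2+\delta)$$
on the rectangle. Choosing first $\kappa$ and then $\delta$ small gives (a) for $W_1$.

The formula for $W_1$ is even in each of $a,b,c,d$. To treat $e$ and $f$, let $\varrho$ be a rotation of order three. Then $W_1\circ\varrho$ is even in $e$ and in $f$. Consider
$$D=e^{-Nv_8/\pi}(W_1-W_1\circ\varrho).$$
By (a) and Lemma \ref{gauge}, $D=O(e^{-\eta N/\pi})$ at the points of $(2h+2\Z)^6$ in its domain. Also $|D|\le C\sqrt Ne^{Cr^2N}$ on $|\alpha|\le rN$, for every $r<\delta$.

Put $R=10^6$ and let $\lambda<\delta/R$. Interpolate in each variable at the $n=\lambda N+O(1)$ points of $2h+2\Z$ in $[-\lambda N,\lambda N]$. On the disc of radius $\lambda N$, the Lagrange operator has norm at most $(2\lambda N)^{n-1}/(n-1)!\le6^n$ for large $N$. By Hermite's formula, its remainder there is at most $2(2/(R-1))^n$ times the supremum on the disc of radius $R\lambda N$. Treating the six variables in turn, we get for $|\alpha|\le\lambda N$
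$$|D|\le C\,6^{6n}e^{-\eta N/\pi}+C\sqrt N\Big(\frac{2\cdot6^5}{R-1}\Big)^ne^{CR^2\lambda^2N}.$$
The bracket is less than $e^{-4}$. So both terms decay exponentially if $\lambda$ is small.

Hence, on $|\alpha|\le\lambda N$, every change of signs alters $W_1$ by $O(e^{N(v_8-\eta')/\pi})$ for some $\eta'>0$. Let $W^\circ$ be the average of $W_1$ over the $64$ changes of signs. On a smaller polydisc these errors are exponentially smaller than $W_1$. This forces $A$ and $V$ to be even, and proves (a) and (b).

The main theorem of \cite{CM} says that $\frac\pi{2N}\log(\tet(\alpha)\tet(-\alpha))$ tends to the volume in (c), along even integer colors with $N$ odd and $\pi\alpha/N\to\theta$. So (c) follows from Lemma \ref{gauge}.
\end{proof}

\section{Surgery on fundamental shadow links}
\subsection{Fundamental shadow links}
A \emph{block} is $S^3$ with balls around the four vertices of a planar tetrahedral graph removed. Glue $m$ blocks along their boundary spheres, matching the ends of the edges, to form a closed connected oriented manifold. The edges form a \emph{fundamental shadow link} $J$ in $M_0=\#^{m+1}S^2\times S^1$. Its complement is hyperbolic of volume $2mv_8$ \cite{CT}, and its Chern--Simons invariant lies in $\frac{\pi^2}2\Z$ \cite[\S2.4]{WY}.

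Let $\mu_r$ be the meridian of the component $J_r$. The planar framings of the edges join up to a longitude $\lambda_r$, which may differ from an integral one by a half twist. Any framing has the form $\lambda_r+g_r\mu_r$ with $g_r\in\frac12\Z$, and $g_r$ is its \emph{gleam}.

Write $J=J_1\cup\dots\cup J_p\cup K$ with $p\ge1$ and $K\neq\emptyset$. Let $M(g)$ be the result of surgery on $J_1,\dots,J_p$ with gleams $g=(g_1,\dots,g_p)$. We regard $K$ as a link in $M(g)$, with any framing.

\subsection{The complex volume}
For $\theta\in\C^p$, let $\theta_v\in\C^6$ be the induced values on the edges of the block $v$, with $0$ on the edges of $K$. Put
$$\V(\theta)=2\sum_vV(\theta_v),\qquad\Psi(\theta)=\V(\theta)+\sum_{r=1}^p\big(ig_r\theta_r^2-2\pi i\theta_r\big).$$
If $J_r$ consists of $l_r$ edges, then $\V=2mv_8-\frac12\sum l_r\theta_r^2+O(|\theta|^4)$. Fix $\delta<\delta_0/2$ so small that $\re\V(x+iy)$ has negative definite Hessian in $x$ for $|x+iy|\le2\pi\delta$.

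\begin{lemma}\label{geom}
If all $|g_r|$ are large, then $K$ is hyperbolic in $M(g)$, and $\Psi$ has a critical point $\theta^*$ with $\theta_r^*=O(|g_r|^{-1})$ and $0<-\im\theta_r^*=O(g_r^{-2})$. Moreover
$$\Psi(\theta^*)\equiv\Vol(K)+i\CS(K)\pmod{\pi^2i/2}.$$
\end{lemma}
\begin{proof}
By evenness, $\partial_r\V=-\theta_r\kappa_r(\theta)$ with $\kappa_r(0)=l_r>0$. The critical equations are $\theta_r=\pi/(g_r+i\kappa_r(\theta)/2)$. The contraction principle gives $\theta^*$ and the estimates.

The rest follows \cite[\S2.2 and \S2.4]{WY}. For small positive $\theta$, doubled truncated tetrahedra glue to a cone structure on $(M_0,J)$. The logarithmic holonomies of $\mu_r$ and $\lambda_r$ are $u_r=2i\theta_r$ and $v_r=-\operatorname{length}(J_r)$. By Schl\"afli's formula $v_r=\partial_r\V$, and this continues analytically to complex $\theta$. So the Neumann--Zagier potential, characterized by $\partial\Phi/\partial u_r=v_r/2$, satisfies $\Phi/i=\V+i\CS(J)$.

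The critical equations are Thurston's filling equations $v_r+g_ru_r=2\pi i$. For their small solution, the formula of \cite{NZ,Y} reads
$$\Vol(K)+i\CS(K)\equiv\frac\Phi i-\sum_r\frac{u_rv_r}{4i}-\frac\pi2\sum_ru_r\pmod{\pi^2i}.$$
A half-integral longitude does no harm, since $\Phi-\sum u_rv_r/4$ does not depend on the longitudes. The right side equals $\Psi(\theta^*)+i\CS(J)$.
\end{proof}

\subsection{The sum near the complete structure}
Let $a_N$ be a point of $\Z+\frac12$ nearest to $\delta N$.

\begin{lemma}\label{sum}
Let all $|g_r|$ be large. Let $F_N(\alpha)$ be holomorphic for $|\alpha|<2\delta N$ and even in each of its $p$ variables, with
$F_N=(A_0(\theta)+O(1/N))e^{N\V(\theta)/2\pi}$ for a holomorphic $A_0$. Let each $\xi_r$ have distance between a positive constant and $1/10$ from $\Z$. Then, for some $\eta'>0$,
$$\sum_{\substack{\alpha\in\xi+2\Z^p\\|\re\alpha|<a_N}}F_N(\alpha)\prod_r\dd(\alpha_r)q^{g_r\alpha_r^2/2}=I_N+O\big(e^{N(\Vol(K)-\eta')/2\pi}\big).$$
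Here $I_N$ does not depend on $\xi$, and
$$I_N=(-1)^{p(N-1)}N^{3p/2}e^{N\Psi(\theta^*)/2\pi}\big(C_0A_0(\theta^*)+O(1/N)\big),$$
where $C_0\ne0$ depends only on $\Psi$.
\end{lemma}
\begin{proof}
Let $\varphi$ be an odd holomorphic function of one variable. For a rectangle symmetric about $0$, the residue theorem gives
$$\sum_{\alpha\in\xi+2\Z}\frac{\varphi(\alpha)}{\sin\pi\alpha}=\frac1{4i}\oint\frac{\varphi(\alpha)\,d\alpha}{\cos\pi\xi-\cos\pi\alpha},$$
the sum being over the points inside. Opposite sides contribute equally. Apply this in each variable, with the rectangle $|\re\alpha_r|\le a_N$, $|\im\alpha_r|\le N|\im\theta_r^*|/\pi$. The kernels are bounded on these contours.

With $\theta=x+iy$, the modulus of the integrand is at most
$$N^C\exp\frac N{2\pi}\Big(\re\V(\theta)-2\sum_rg_rx_ry_r\Big).$$
Here $g_rx_ry_r=O(|g_r|^{-1})$. If some variable is on a vertical side, the bracket is less than $2mv_8$ by a constant depending only on $\delta$ and $J$. Such parts belong to the error term, since $\Vol(K)\to2mv_8$ as all $|g_r|\to\infty$.

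There remains the product of the lower sides, which is a piece of the plane $y=\im\theta^*$. On it the $r$-th kernel is $-2e^{-\pi i\alpha_r}(1+O(e^{N\im\theta_r^*}))$. The function $\re\Psi$ is strictly concave on this piece, with maximum $\Vol(K)$ at $\theta^*$. So we may drop the $O$-terms, which leaves
$$I_N=\int F_N(\alpha)\prod_r(-1)^{N-1}iN\sin\theta_r\;q^{g_r\alpha_r^2/2}e^{-\pi i\alpha_r}\,d\alpha_r.$$
Its phase function is $N\Psi/2\pi$. The saddle point method gives the formula, with $C_0\neq0$ because $\sin\theta_r^*\ne0$.
\end{proof}

\subsection{The state sum}\label{state}
Let $N$ be odd. Gluing the blocks along a spanning tree gives a planar trivalent graph in $S^3$, a connected sum at vertices of $m$ tetrahedral graphs. Each of the other $m+1$ gluings is realized by a tube, embedded in any way, which joins two vertices, carries three strands, and is encircled by a $0$-framed unknot $O_j$. So $M(g)$ is presented by
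$$L=J_1\cup\dots\cup J_p\cup O_1\cup\dots\cup O_{m+1}.$$

Assume that $\mu_1,\dots,\mu_p$ have infinite order in $H_1(M(g)\setminus K)$. Choose a real cohomology class which is nonzero on all of them, and let $\eps$ be its values on the meridians of $K\cup L$. Then $(\B\eps)_j=0$ for $j\in L$, and the signed sum of $\eps$ at each gluing sphere is $0$. Passing the $j$-th tube across $J_1$ is a handle slide, and it changes the value at $O_j$ by $\pm\eps_1$. After such slides and a rescaling, Lemma \ref{limit} applies.

Let $|s|=1$. For $t\in\Z^p$, extended by $0$ to $K$, color $J$ by $\alpha=t+s\eps$. Let $Y(\alpha)$ be the sum of Lemma \ref{limit} taken over the colors of the $O_j$ only. Thus
\begin{equation}\label{Z}
Z(s)=\sum_{t\in H_N^p}\ \prod_{r=1}^p\dd(\alpha_r)\ Y(\alpha).
\end{equation}

\begin{lemma}\label{Y}
{\rm(a)} If the signed sum of the colors at every gluing sphere lies in $H_N$, then
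$$Y(\alpha)=N^{3(m+1)}\prod_r\vartheta(\alpha_r)^{g_r}\prod_v\tet(\alpha_v),$$
where $r$ runs over all components of $J$.

{\rm(b)} If $t\in H_N^p$, then either $Y(\alpha)=0$, or there are admissible $\alpha_v'\equiv\alpha_v\pmod{2N}$ with
$$|Y(\alpha)|^2\le CN^{6(m+1)}\prod_v|\tet(\alpha'_v)\tet(-\alpha'_v)|.$$

{\rm(c)} If $x\in\Z^p$ and $x\equiv t\pmod2$, then $Y(\alpha+Nx)=i^{-Nx\cdot\B x}\,Y(\alpha)$.
\end{lemma}
\begin{proof}
(a) Cut the tubes by (G4) and retract them. Then use (G2) to restore the planar framing, and (G1) to separate the tetrahedra. By the definition of the gleam, the total twist on $J_r$ is $g_r$.

(c) Let $\mathcal C$ be the one-dimensional module of weight $N$, so that $\X_{\alpha+N}=\X_\alpha\otimes\mathcal C$. It has quantum dimension $1$ and twist $i^N$. Its double braiding with $\X_\beta$ is the scalar $e^{\pi i\beta}$. So the shift by $Nx$ multiplies $Y$ by
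$$i^{Nx\cdot\B x}e^{\pi ix\cdot\B(t+s\eps)}=i^{(N+2)x\cdot\B x}=i^{-Nx\cdot\B x}.$$

(b) The signed sum at a sphere now lies in $H_N+2Nk$ for some $k$. Split off a strand $\mathcal C^{2k}$ there. Such strands can be moved across all others at the cost of factors $e^{\pm2\pi iks\eps_j}$, which are bounded. So the proof of (a) still applies. Either $Y=0$, or $Y$ is a bounded factor times $N^{3(m+1)}$ times a product of $m$ tetrahedral graphs with admissible colors $\alpha_v'$. Their vertices need not have the normalization of \cite{CM}, but the two vertices at each sphere are dual vectors in one-dimensional spaces.

To remove this ambiguity, note that $Y(\alpha)=Y(-\alpha)$, where $s$ also changes sign. Indeed, the automorphism $\mathsf E\leftrightarrow\mathsf F$, $\mathsf H\mapsto-\mathsf H$ exchanges the tensor factors of the coproduct and of the $R$-matrix, so a link invariant is unchanged when all its colors are dualized. Evaluate $Y(-\alpha)$ using, at each vertex, the vector dual to the one used for $Y(\alpha)$. The product of the two tetrahedra of a block then does not depend on the normalization. Up to bounded twist factors it is $\tet(\alpha'_v)\tet(-\alpha'_v)$.
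\end{proof}

\section{Volume conjecture for highly twisted knots}
\subsection{Long fillings}
\begin{theorem}\label{t3}
For each $J=J_1\cup\dots\cup J_p\cup K$ there is $g_0$ with the following property. Suppose that all $|g_r|\ge g_0$ and that $\mu_1,\dots,\mu_p$ have infinite order in $H_1(M(g)\setminus K)$. Then $K$ is hyperbolic, and it satisfies {\rm(i)} and {\rm(ii)} of Theorem \ref{t1} with $M=M(g)$.
\end{theorem}
\begin{proof}
Call $x\in(\Z/2)^p$ \emph{null} if its sum at every gluing sphere is even. This means that the corresponding sublink is null-homologous modulo $2$ in $M_0$, or equivalently that it links each $O_j$ evenly.

Let $|s|=1$. By Lemmas \ref{bound} and \ref{Y}(b), the terms of \eqref{Z} contribute $O(e^{N(mv_8-\eta)/\pi})$, except those with $|t-Nx|<a_N$ for an integer vector $x$ which is null modulo $2$. Translate these by $-Nx$, using Lemma \ref{Y}(c) and $\dd(\alpha+N)=\dd(\alpha)$. For each null class $x$ we obtain $i^{-Nx\cdot\B x}$ times a sum over $t\equiv x\pmod2$, $|t|<a_N$.

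Lemma \ref{Y}(a) applies to these sums. The factors $G$ of Lemma \ref{gauge} cancel, because the two vertices at a sphere have opposite colors. By Lemma \ref{local}(a) we may replace $W$ by $W^\circ$, with an error of the same form as before. The constants $\eta$ do not depend on $g$. So we can choose $g_0$ such that these errors are exponentially smaller than $e^{N\Vol(K)/2\pi}$.

Now apply Lemma \ref{sum} with $\xi=x+s\eps$ and $F_N=N^{-m/2}\prod_vW^\circ(\alpha_v)$. The colors of $K$ are bounded and $V$ is even, so $A_0=\prod_vA(\theta_v)$ does not depend on $s$. Since $I_N$ is the same for all $x$, we get
\begin{equation}\label{fin}
Z(s)=N^{3+3m/2}\,\Theta_N\,I_N\sum_{x\text{ null}}i^{-Nx\cdot\B x}+O\big(e^{N(\Vol(K)-\eta'')/2\pi}\big)
\end{equation}
with $\eta''>0$. Here $\Theta_N=\prod_r\vartheta(0)^{g_r}(1+O(1/N))$, the product being over all components of $J$. The estimate is uniform on $|s|=1$, and $Z(0)$ is the mean of $Z$ over this circle.

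The $O_j$ are $0$-framed and mutually unlinked. So the sum over null $x$ is $2^{-m-1}$ times the Gauss sum
$$\mathcal G_N=\sum_{x\in(\Z/2)^L}i^{-Nx\cdot\B x}.$$
Up to complex conjugation, this is the sum which computes $\tau_3(M)$. By \cite[Theorem 6.3]{KM}, it vanishes exactly when $M$ is odd, and otherwise $|\mathcal G_N|^2$ is a power of $2$. If $M$ is odd, \eqref{fin} and Lemma \ref{limit} give (ii).

Let $M$ be even. Then $\mathcal G_N$ is a Gaussian integer whose norm is a power of $2$, and $\mathcal G_{N+2}=\overline{\mathcal G_N}$. So it is a nonzero constant times a fourth root of unity. Up to $1+O(1/N)$, the same holds for $\psi_\pm$ and for
$$\vartheta(0)^{g_r}=e^{\pi ig_r}e^{-\pi ig_rN/2}\big(1+O(1/N)\big).$$
It also holds for the factor $e^{\pi ikN/4}$ which comes from the congruence in Lemma \ref{geom}. Finally, the exponent of $N$ in $\GK_N$ is
$$3+\frac{3m}2+\frac{3p}2-\frac{3(p+m+1)}2=\frac32.$$
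This proves (i).
\end{proof}

\subsection{Knots in a given three manifold}
We recall some facts on shadows from \cite[Chapter IX]{T} and \cite[\S3]{CT}. Let $P$ be a simple polyhedron whose singular graph is connected and has $m\ge1$ vertices. Suppose that its regions are discs with gleams, except for one annulus along $\partial P$. Then $P$ thickens to a four manifold $\mathcal W$, and $K=\partial P$ is a knot in $\partial\mathcal W$. The pair $(\partial\mathcal W,K)$ is $(M(g),K)$ for a fundamental shadow link which depends only on $P$, with a block for each vertex and a component for each region. The meridian $\mu_R$ bounds a disc in $\mathcal W$ which meets $P$ in one point of the region $R$. The intersection number of a relative $2$-cycle $z$ with a $2$-cycle $y$ is $\sum_Rg(R)z(R)y(R)$.

\begin{proof}[Proof of Theorem \ref{t1}]
Take a connected diagram on $S^2$, with at least one crossing, of a surgery link for $M$. Let $P_0$ be $S^2$ with a disc attached along each component. With suitable gleams it is a shadow of the trace of the surgery blown up once, so $\partial\mathcal W=M$. Its regions are discs, and $H_1(P_0)=0$. Every region is in the support of some $2$-cycle, so there is an integral $2$-cycle $y_0$ which is nonzero on all regions.

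Choose a generic closed curve $\gamma$ on $P_0$ which has, in every region, two adjacent parallel arcs with the same direction. Put $P=P_0\cup(\gamma\times[0,1])$. Since $\gamma$ is connected and meets the singular set, it cuts each region $R$ of $P_0$ into discs $R'$, and the singular graph of $P$ is connected. By adding kinks to $\gamma$ we make the number $m$ of vertices as large as we wish.

Let $z$ be an integral $2$-chain on $P$ with boundary $\partial P$. Adding a multiple of $y_0$, we may assume that $z(R')\ne0$ for all $R'$. Because of the parallel arcs, $z$ takes three consecutive values on the discs $R'$ in each $R$.

A knot in $M$ which projects to $\gamma$ gives gleams on the $R'$ that add up to the gleam of $R$. We may change them by any integers $k(R')$ with
\begin{equation}\label{e1}
\sum_{R'\subset R}k(R')=0\quad\text{for each }R.
\end{equation}
This changes the knot but not $\mathcal W$, since $P$ collapses to $P_0$ and gleams add up under the collapse.

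The group $H_2(P_0)$ is a direct summand of the group of $2$-chains. So, before the change, $z\cdot y=\sum_Rn(R)y(R)$ for some integers $n(R)$. We require
\begin{equation}\label{e2}
\sum_{R'\subset R}k(R')z(R')=-n(R)\quad\text{for each }R.
\end{equation}
The system \eqref{e1}, \eqref{e2} has an integral solution, because $z$ takes two consecutive values in each $R$. Because it takes three values, each unknown is nonzero in some solution of the homogeneous system. So there is an integral homogeneous solution with no zero entry. Adding a large multiple of it, we make all gleams as large as we wish in absolute value.

Now $z\cdot y=0$ for all $y\in H_2(\mathcal W)$, so $z$ vanishes in $H_2(\mathcal W,\partial\mathcal W;\mathbb Q)$. It is therefore homologous, relative to $K$, to a rational chain in $M$ with boundary $K$. This chain has intersection number $\pm z(R')\ne0$ with $\mu_{R'}$. So every $\mu_{R'}$ has infinite order in $H_1(M\setminus K)$, and Theorem \ref{t3} applies. As the gleams grow, $\Vol(K)$ tends to $2mv_8$.
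\end{proof}

\subsection{Two-bridge knots}
Here $N\ge2$ is arbitrary. Let $\Gamma$ be a planar graph obtained from the tetrahedral graph by replacing a vertex with a triangle $m-1$ times. Let $E$ be a set of $p=m+1$ edges which meets each vertex exactly once. Let $K(n)$ be the link obtained by replacing each edge $r\in E$ with two parallel strands having $n_r$ half twists. These links need not satisfy the homological hypothesis of Theorem \ref{t3}, so we use another deformation of the colors.

\begin{theorem}\label{t4}
If all $|n_r|$ are sufficiently large, then $K(n)$ is hyperbolic, and $\langle K(n)\rangle_N$ is given by the right side of \eqref{main} with $\omega_N^8=1$.
\end{theorem}
\begin{proof}
Add a crossing circle around each twist region, and cut the complement along the twice punctured discs which they bound. What is left is the complement of $\Gamma$, which consists of $m$ blocks. So $K(n)\subset S^3$ has the form $K\subset M(g)$ with $g_r=n_r/2$, and $J$ depends only on the parities of the $n_r$.

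Since $\Gamma$ has no bridge, it has a real flow $\eps$ with $0<|\eps|\le1/10$ on every edge. Color the edges outside $E$ by $s\eps$. Then the strands enter the twist region $r$ with colors $2a,2b$ and must leave it with colors $2c,-2d$, where $a+b=c-d=s\eps_r/2$. After the crossings, join the two strands by a new edge, a \emph{rung}, of color $2f$ with $f=c-a-h$. We obtain an admissibly colored graph $K^+$.

The Clebsch--Gordan coefficients of \cite[\S1.3]{CM} have denominators which involve the color of only one leg, and this leg can be chosen freely. The denominators do not vanish if that color has absolute value less than $1$. So the rungs, and $\ADO(K^+)$, are holomorphic for $|s|\le1$.

By (G3), a rung equals the sum, over $2e\in s\eps_r+H_N$, of $\dd(2e)\tet(2a,\dots,2f)$ times the fusion of the two strands into an edge $2e$. In \eqref{cm} we now have $k_1=0$ and $k_4=2h$, so only $z=0$ occurs and
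$$(-1)^{N-1}\tet=\qb{2b+k_2}{2b}\qb{2d+k_3}{2d}=\frac{\sigma(b-a+e)\,\sigma(c+d-e)}{NS(2b)S(2d)}.$$
If $c=a$ and $d=-b$, this does not depend on $e$, and it tends to $1$ as $b\to0$. Hence, by continuity, each rung is $\pm$ the identity at $s=0$. Put
$$Z(s)=\ADO(K^+)\prod_{r\in E}NS(2b)S(2d).$$
Then $Z$ is holomorphic for $|s|\le1$, and $Z(0)$ is $\langle K(n)\rangle_N$ up to sign and a fixed power of $\vartheta(0)$.

Let $|s|=1$. Fuse all rungs and remove the crossings by (G2). This gives back $\Gamma$, whose invariant is a product of $m$ tetrahedra, or zero if one of them is not admissible. In this product the factors $G$ cancel, except those at the vertices of $\Gamma$. The two factors at the ends of $r$ combine with the rung to give
\begin{align*}
w_r&=\sigma(b-a+e)\,\sigma(c+d-e)\,G(a,b,-e)\,G(d,e,-c)\\
&=\big(\sigma(b-a+e)\,\sigma(b-a-e)\,\sigma(c+d+e)\,\sigma(c+d-e)\big)^{1/2},
\end{align*}
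which is even in $\alpha_r=2e$. Therefore
$$Z(s)=\Theta_N\,N^{-2m}\sum_{\alpha\in s\eps+H_N^p}\ \prod_{r\in E}\dd(\alpha_r)\,q^{g_r\alpha_r^2/2}\,w_r\ \prod_vW(\alpha_v).$$
The sum is over admissible colorings, and $\Theta_N$ is a sign times a fixed half-integral power of $\vartheta(0)$ times $1+O(1/N)$.

The bound on $(\log\sigma)'$ gives $|w_r|\le N^C$. Each vertex of $\Gamma$ has two edges with bounded colors, so the exceptional case of Lemma \ref{bound} can occur in all blocks only for $x=0$. By Lemmas \ref{gauge}, \ref{bound} and \ref{local}, we may restrict the sum to $|\re\alpha|<a_N$ and replace $W$ by $W^\circ$, as in the proof of Theorem \ref{t3}. For $|\alpha|<2\delta N$, formula \eqref{sig} gives
$$w_r=(2\cos(\theta_r/2))^{b-a+c+d}\big(1+O(1/N)\big),$$
and the exponent is a constant multiple of $s$.

So Lemma \ref{sum} applies, with $A_0(\theta^*)=e^{\beta s}\prod_vA(\theta^*_v)$ for a constant $\beta$. The mean of $e^{\beta s}$ over $|s|=1$ is $1$, so the leading coefficient of $Z(0)$ is not zero. The exponent of $N$ is $-2m+m/2+3p/2=3/2$. Lemma \ref{geom} and the formula for $\vartheta(0)^g$ give \eqref{main} with $\omega_N^8=1$.
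\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Replace each of the $k$ twist regions of the standard two-bridge diagram by an edge. In the resulting graph, the two ends of the first edge and one end of the second edge span a triangle. Contracting this triangle gives the graph for $k-1$ twist regions, and for $k=2$ the graph is tetrahedral. So Theorem \ref{t4} applies with $m=k-1$. As all $|n_j|\to\infty$, the volumes of these links tend to $2(k-1)v_8$.
\end{proof}

\end{document}
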